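# Hall algebras of linear quivers and the complexity of modular characters of symmetric groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that computing the formal characters of the simple modules of symmetric groups over prime fields is PSPACE-complete. It follows that the decomposition numbers of symmetric groups cannot be written as signed counts of efficiently recognizable objects, unless $\mathrm{PSPACE}=\mathrm P^{\#\mathrm P}$. The same conclusion holds for Hecke algebras in each fixed odd characteristic, in contrast with characteristic zero, where the canonical basis of the Fock space gives such a formula. The proof realizes the rank of the Euler class of an arbitrary quiver Grassmannian as a coefficient of a monomial in the $p$-canonical basis of the Hall algebra of the linear quiver.

## 1. Introduction

Lascoux, Leclerc and Thibon [LLT, LT] conjectured that the canonical basis of the $q$-deformed Fock space gives the decomposition numbers of Hecke algebras and quantum Schur algebras at complex roots of unity. This was proved by Ariki [Ar] and by Varagnolo and Vasserot [VV1]. Deng and Xiao [DX] identified the Fock space with the basic representation of the double Ringel–Hall algebra of a cyclic quiver, and constructed the canonical basis from monomials in that algebra. Such a construction expresses each decomposition number as a signed count of combinatorial objects of polynomial size (see Remark 7.2).

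The problem behind this theory is to find the decomposition numbers of symmetric groups in characteristic $p$. James conjectured that they agree with the characteristic zero numbers in blocks of weight less than $p$. Williamson [W1] disproved this; see [Sp] for the minimal counterexample among Hecke algebras. In general the canonical basis has to be replaced by the $p$-canonical basis, defined through parity sheaves [JMW, Mak, RW]. The known ways of computing that basis require the ranks modulo $p$ of exponentially large matrices. It is natural to ask whether a combinatorial formula, possibly with signs, could avoid this.

We show that no such formula exists, under a standard hypothesis of complexity theory. Let $D^\mu$ be the simple $\mathbb F_p\mathfrak S_n$-module labelled by a $p$-regular partition $\mu$. For $\mathbf i\in(\mathbb Z/p)^n$, let $e(\mathbf i)D^\mu$ be the simultaneous generalized eigenspace of the Jucys–Murphy elements. Our main result, Theorem 6.2, is that **the function $(p,\mu,\mathbf i)\mapsto\dim e(\mathbf i)D^\mu$ is PSPACE-complete.** Theorem 7.1 deduces that the decomposition numbers are not a difference of two $\#\mathrm P$ functions unless $\mathrm{PSPACE}=\mathrm P^{\#\mathrm P}$. Moreover, they lie outside the whole counting hierarchy unless that hierarchy collapses. All inputs are written in unary, and reductions are polynomial-time Turing reductions.

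The hardness results we know in this subject, such as [Na, IPP], concern characteristic zero and stay within the counting hierarchy. The closest earlier work is Williamson's [W1, W2], which encodes certain integers as $1\times1$ intersection forms. We take from it the idea of prescribing an intersection form through an Euler class, but we prescribe whole matrices of exponential size. Theorem 4.2, which does this, is in the spirit of Reineke's universality theorem for quiver Grassmannians [Re]. The simulation of computations by binomial relations in Section 5 goes back to Mayr and Meyer [MM].

Section 2 recalls how monomials in the Hall algebra determine characters of quiver Hecke algebras. Section 3 introduces ranks of Euler classes, and Section 4 realizes them over the linear quiver. Section 5 shows that these ranks are hard to compute. The last two sections treat symmetric groups and their decomposition numbers.

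## 2. Multisegments, flags and simple modules

In this section we recall the geometric description of weight multiplicities, and locate each simple module in the crystal.

Let $\Delta_\infty$ be the quiver with vertex set $\mathbb Z$ and arrows $c\to c+1$. For $s<r$, let $S(s,r]$ be its indecomposable complex representation with top $S_{s+1}$ and socle $S_r$. A multisegment $\mathfrak m$ is a finite sum of segments $(s,r]$. It defines a representation $M(\mathfrak m)$, and an orbit $\mathcal O_{\mathfrak m}$ of the base change group $G$ in the representation space $E$ of its dimension vector $\beta$.

A *word* is a sequence $\nu=(c_1^{(a_1)},\dots,c_T^{(a_T)})$. A *flag of type $\nu$* in $M$ is a chain of subrepresentations
$$0=M^0\subset\dots\subset M^T=M,\qquad M^\tau/M^{\tau-1}\cong a_\tau S_{c_\tau}.$$
The pairs consisting of a point of $E$ and a flag of type $\nu$ in it form a smooth irreducible variety $X_\nu$. The projection $\pi_\nu:X_\nu\to E$ is proper, and we denote its fibre over $M$ by $\mathrm{Fl}_\nu(M)$. Put $\nu!=\prod a_\tau!$ and $\mathbf i(\nu)=c_T^{a_T}\cdots c_1^{a_1}$, where $c^a$ means $c$ repeated $a$ times.

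Fix a field $\mathbb F$, and let $R_\beta$ be the quiver Hecke algebra of $\Delta_\infty$ over $\mathbb F$ [KL]. We use the following two results.

**(2.a)** ([VV2] in characteristic zero, [Mak] in general.) The algebra $R_\beta$ is the equivariant Ext-algebra of the sum of the complexes $\pi_{\nu*}\mathbb F$ with all $a_\tau=1$, and $e(\mathbf i(\nu))$ projects onto the summand indexed by $\nu$. Every $\pi_{\nu*}\mathbb F$ is a sum of shifts of parity sheaves $\mathcal E(\mathfrak m)$, where $\mathcal E(\mathfrak m)$ has support $\overline{\mathcal O}_{\mathfrak m}$. Thus the simple graded modules, up to shift, are absolutely simple modules $L(\mathfrak m)$ indexed by multisegments. If $[\nu:\mathfrak m]$ is the number of shifts of $\mathcal E(\mathfrak m)$ in $\pi_{\nu*}\mathbb F$, then
$$\dim e(\mathbf i(\nu))L(\mathfrak m)=\nu!\,[\nu:\mathfrak m].$$
The opposite convention for reading sequences differs from ours by an automorphism of $R_\beta$.

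The numbers $[\nu:\mathfrak m]$ are the coefficients, at $v=1$, of a monomial of the Hall algebra of $\Delta_\infty$ in its $p$-canonical basis.

**(2.b)** ([JMW, §3]; see also [W2].) The number $[\nu:\mathfrak m]$ is the total rank of the intersection form of the fibre $F=\mathrm{Fl}_\nu(M(\mathfrak m))$, taken inside the preimage of a transversal slice to $\mathcal O_{\mathfrak m}$. In particular, suppose that $F$ is smooth, with normal bundle $\mathcal N$ in this preimage. Then $[\nu:\mathfrak m]$ is the rank of multiplication by the Euler class $e(\mathcal N)$ on $H^*(F;\mathbb F)$.

**Lemma 2.1.** *Every nonempty fibre of $\pi_\nu$ is connected.*

*Proof.* The image of $\pi_\nu$ is closed, irreducible and $G$-stable. Hence it is the closure of an orbit $\mathcal O$, and it is normal by [ADK]. Since $\pi_\nu^{-1}(\mathcal O)$ is irreducible and stabilizers in $G$ are connected, the fibres over $\mathcal O$ are irreducible. Now apply Zariski's main theorem. ∎

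A *weight* of a module $L$ is a sequence $\mathbf i$ with $e(\mathbf i)L\ne0$. For simple $L$, let $\tilde f_cL$ be the simple head of the induced module $L\circ L(c)$. Suppose that $a$ is the largest number of letters $c$ at the end of a weight of $L$. Then $L=\tilde f_c^{\,a}L'$ for a simple module $L'$, whose weights are the $\mathbf j$ such that $\mathbf jc^a$ is a weight of $L$ [KL, §3.2].

Let $\mathfrak m$ be supported on $\{1,\dots,K\}$. Define a word $\nu(\mathfrak m)$ by listing, for $r=1,\dots,K$ and then $c=r,r-1,\dots,1$, the letter $c^{(a)}$, where $a$ counts the segments $(s,r]$ of $\mathfrak m$ with $s<c$.

**Lemma 2.2.** *If $\nu(\mathfrak m)=(c_1^{(a_1)},\dots,c_T^{(a_T)})$, then $L(\mathfrak m)=\tilde f_{c_1}^{\,a_1}\cdots\tilde f_{c_T}^{\,a_T}\mathbf 1$.*

*Proof.* Write $\nu=\nu(\mathfrak m)$ and $M=M(\mathfrak m)=\bigoplus M_{(r)}$, where $M_{(r)}$ collects the indecomposable summands with socle $S_r$. Removing $M_{(1)},M_{(2)},\dots$ in turn, one socle layer at a time, gives a flag of type $\nu$. Each step $M^\tau/M^{\tau-1}$ is the entire $S_{c_\tau}$-isotypic part of the socle of $M/M^{\tau-1}$. So this flag is unique.

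We have $\operatorname{Ext}^1(M_{(r')},M_{(r)})=0$ for $r'\ge r$. Hence on a dense open subset of $X_\nu$ the relevant subquotients are the rigid modules $M_{(r)}$, and the extensions between them split. Thus $\pi_\nu$ is birational onto $\overline{\mathcal O}_{\mathfrak m}$, and $\mathbf i(\nu)$ is a weight of $L(\mathfrak m)$.

Conversely, by (2.a), every weight of $L(\mathfrak m)$ comes from a composition series of $M$. Therefore $a_1,a_2,\dots$ are successively maximal, and the assertion follows. ∎

## 3. Euler classes of quiver Grassmannians

In this section we define the ranks that will be realized, and show how to remove parallel arrows.

A *datum* $\Gamma$ is a finite acyclic quiver with integers $0<u_a<d_a$ at each vertex $a$. Let $V_a=\mathbb C^{d_a}$ and $Y_\Gamma=\prod_a\mathrm{Gr}(u_a,V_a)$, with tautological bundles $U_a$. Put
$$e_\Gamma=\prod_{a\to b}e\big(\mathcal{H}om(U_a,V_b/U_b)\big)\in H^*(Y_\Gamma;\mathbb F).$$
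This is the class of the quiver Grassmannian of a general representation. Let $\rho(\Gamma)$ be the rank of multiplication by $e_\Gamma$.

**Lemma 3.1.** *Suppose that the arrows ending at a vertex $z$ start at $a_1,\dots,a_t$, with repetitions allowed, and that $d_z=\sum d_{a_i}$ and $u_z=\sum u_{a_i}$. Form $\Gamma^-$ by deleting $z$ and replacing each arrow $z\to b$ by arrows $a_1\to b,\dots,a_t\to b$. Then $\rho(\Gamma)=\rho(\Gamma^-)$.*

*Proof.* Identify $V_z$ with $\bigoplus V_{a_i}$. Setting $U_z=\bigoplus U_{a_i}$ defines a section $\iota:Y_{\Gamma^-}\to Y_\Gamma$ of the projection. Its image is the transversal zero locus of the natural section of $\mathcal{H}om(\bigoplus U_{a_i},V_z/U_z)$. The projection formula gives $e_\Gamma f=\iota_*(e_{\Gamma^-}\,\iota^*f)$. As $\iota$ is a section, $\iota^*$ is surjective and $\iota_*$ is injective. ∎

In particular, $\rho$ is unchanged if an arrow $a\to b$ is *subdivided* as $a\to z\to b$ with $(d_z,u_z)=(d_a,u_a)$.

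**Corollary 3.2.** *Suppose that $\Gamma$ has $N$ vertices, with at most $q$ arrows between any two, where $q\ge2$. One can construct in polynomial time a datum with the same $\rho$, without parallel arrows, and with $O(N^2\log q)$ vertices and arrows. Its dimensions are at most $q\max d_a$.*

*Proof.* Suppose there are $m\ge1$ arrows $a\to b$. Add a chain $a=a_0\rightrightarrows a_1\rightrightarrows\dots\rightrightarrows a_t$, where $t=\lfloor\log_2m\rfloor$ and $a_i$ carries $(2^id_a,2^iu_a)$. Replace the $m$ arrows by one arrow $a_i\to b$ for each $2^i$ in the binary expansion of $m$. Do this for all pairs, and then subdivide every arrow. By Lemma 3.1, $\rho$ is unchanged. ∎

## 4. Realization over the linear quiver

In this section we show that every $\rho(\Gamma)$ is a multiplicity $[\nu:\mathfrak m]$.

Let $\Gamma$ have no parallel arrows, and let $\Gamma_0,\Gamma_1$ be its sets of vertices and arrows. Number the vertices so that $j>i$ for every arrow $j\to i$. Order the arrows by increasing target, and those with a common target by increasing source. Let $\Gamma'$ be obtained by subdividing each arrow $\gamma:j\to i$ as $j\to\gamma\to i$.

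Put $K=2|\Gamma_0|+2|\Gamma_1|-1$. Divide the *positions* $0,\dots,K$ into consecutive blocks $I_1<I_2<\cdots$, one for each $a\in\Gamma_0$. From the top downwards, $I_a$ consists of:

- one position $s_\gamma$ for each arrow $\gamma$ ending at $a$, in the chosen order;
- two positions $n_a+1$ and $n_a$;
- one position $r_\gamma$ for each arrow $\gamma$ starting at $a$, in the chosen order.

Put $r_a=\max I_a$ and $s_a=\min I_a$. Every vertex $a$ of $\Gamma'$ now has a segment $(s_a,r_a]$, and we set
$$\mathfrak m=\sum_{a\in\Gamma'_0}d_a\,(s_a,r_a].$$

To define $\nu$, place two *tokens* $a^-$ and $a^+$, of sizes $u_a$ and $d_a-u_a$, at position $r_a$ for each $a\in\Gamma_0'$. They are moved down to $s_a$, one token and one step at a time, as follows.

1. For each $a\in\Gamma_0$, move $a^-$ to $n_a$.
2. For each arrow $\gamma:j\to i$ in order, make four moves: move $\gamma^-$ to $s_\gamma$; move $i^+$ from $s_\gamma$ to $s_\gamma-1$; move $j^-$ from $r_\gamma+1$ to $r_\gamma$; move $\gamma^+$ to $s_\gamma$.
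3. For each $a\in\Gamma_0$, move $a^+$ to $s_a$.

A step from $c$ to $c-1$ by a token of size $m$ contributes the next letter $c^{(m)}$ of $\nu$.

Two tokens *meet at $c$* if both are at $c$ at some moment. Here a token also occupies its initial position before it starts and its final position after it stops. Call $(a,b)$ *linked* if $s_a<s_b\le r_a<r_b$.

**Lemma 4.1.**

1. *The tokens $a^-$ and $a^+$ meet only at $r_a$ and $s_a$, and $a^-$ leaves each position first.*
2. *Two tokens of different vertices meet in at most one position.*
3. *If $(a,b)$ is linked, a token of $a$ meets a token of $b$ precisely when they are $a^+$ and $b^-$ and $b\to a$ is an arrow of $\Gamma'$.*

*Proof.* Part (1) is immediate for $a\in\Gamma_1$. For $a\in\Gamma_0$, it holds because $a^-\le n_a<a^+$ throughout stage 2. Tokens of different vertices of $\Gamma$ stay in different blocks and never meet.

Next compare an arrow $\gamma:j\to i$ with a vertex $a\in\Gamma_0$.

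- If $a<i$ or $a>j$, their tokens never meet.
- If $i<a<j$, each token of $\gamma$ passes each token of $a$ once, while the latter is at rest. The segments are nested, so they are not linked.
- The pair $(i,\gamma)$ is linked. The token $i^-$ goes below $s_\gamma$ in stage 1. The token $i^+$ is at $s_\gamma$ when $\gamma^-$ arrives, and leaves before $\gamma^+$ moves. So the only meeting is that of $i^+$ and $\gamma^-$ at $s_\gamma$.
- The pair $(\gamma,j)$ is linked. The token $j^-$ reaches $r_\gamma$ after $\gamma^-$ has left and before $\gamma^+$ leaves. The token $j^+$ gets there only in stage 3. So the only meeting is that of $\gamma^+$ and $j^-$ at $r_\gamma$.

Finally, let $\gamma$ precede $\gamma'$. Their tokens meet at $r_{\gamma'}$ if $s_\gamma<r_{\gamma'}<r_\gamma$, and at $s_\gamma$ if $s_{\gamma'}<s_\gamma<r_{\gamma'}$. They meet nowhere else. If $(\gamma,\gamma')$ is linked, neither condition holds. Both hold exactly when $(\gamma',\gamma)$ is linked, and this cannot happen. Indeed, $s_{\gamma'}<s_\gamma$ forces the arrows to have the same target. Then $\gamma$ has the smaller source, so $r_\gamma<r_{\gamma'}$. ∎

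**Theorem 4.2.** *For every field $\mathbb F$, we have $[\nu:\mathfrak m]=\rho(\Gamma)$.*

*Proof.* Write $M=\bigoplus_aV_a\otimes S(s_a,r_a]$ and $Y=Y_{\Gamma'}$. Given $y=(U_a)\in Y$, define $M^\tau$ at the vertex $c$ as follows. Take the sum, over all $a$ with $c\in(s_a,r_a]$, of $0$, $U_a$ or $V_a$, according as neither token of $a$, only $a^-$, or both have left $c$ after $\tau$ steps. This is a flag of type $\nu$, and we obtain a closed embedding $Y\subset\mathrm{Fl}_\nu(M)$.

Fix $y$. Put $W_{a^-}=U_a$, and choose a complement $W_{a^+}$ to it in $V_a$. For a token $\alpha$, let $(s_\alpha,r_\alpha]$ be its segment and let $t_\alpha(c)$ be the time of its step from $c$ to $c-1$. Set $t_\alpha(r_\alpha+1)=-\infty$ and $t_\alpha(s_\alpha)=+\infty$. Then $\alpha$ is at $c$ between the times $t_\alpha(c+1)$ and $t_\alpha(c)$.

Let $\mathfrak p\subset\mathfrak g=\operatorname{Lie}G$ and $\mathfrak n\subset E$ be the subspaces preserving the flag. At this point of $X_\nu$ we have
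$$\ker d\pi_\nu=\ker(\mathfrak g/\mathfrak p\to E/\mathfrak n),\qquad \operatorname{im}d\pi_\nu=T_M\mathcal O_{\mathfrak m}+\mathfrak n,$$
where the first map is the commutator with the structure maps of $M$.

*The fibre.* The kernel equals $\bigoplus_{\alpha,\alpha'}\operatorname{Hom}(W_\alpha,W_{\alpha'})\otimes Z_{\alpha\alpha'}$. Here $Z_{\alpha\alpha'}$ is the space of functions $\varphi:\mathbb Z\to\mathbb C$ such that:

- (i) $\varphi(c)=0$ unless $c$ lies in both segments and $t_\alpha(c)<t_{\alpha'}(c)$;
- (ii) $\varphi(c)=\varphi(c+1)$ whenever $c\in(s_\alpha,r_\alpha]$, $c+1\in(s_{\alpha'},r_{\alpha'}]$ and $t_\alpha(c)<t_{\alpha'}(c+1)$.

Let $\varphi\ne0$, and let $c_1\le c_2$ be the least and greatest points of its support. Applying (ii) at $c_2$ and (i) gives
$$t_{\alpha'}(c_2+1)<t_\alpha(c_2)<t_{\alpha'}(c_2),$$
so the tokens meet at $c_2$. Applying (ii) at $c_1-1$ and (i) gives
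$$t_\alpha(c_1)<t_{\alpha'}(c_1)<t_\alpha(c_1-1),$$
so they also meet at $c_1-1$.

By (i) and Lemma 4.1, this forces $(\alpha,\alpha')=(a^-,a^+)$ and $c_2=r_a$. Evaluation at $r_a$ is therefore injective on $Z_{a^-a^+}$, and all other $Z_{\alpha\alpha'}$ vanish. Hence
$$\dim\ker d\pi_\nu\le\sum_au_a(d_a-u_a)=\dim Y.$$
So the scheme-theoretic fibre is smooth along $Y$ and has $Y$ as a connected component. By Lemma 2.1, $\mathrm{Fl}_\nu(M)=Y$.

*The normal bundle.* The differential of $\pi_\nu$ identifies $\mathcal N_y$ with the image of $\mathfrak n$ in
$$E/T_M\mathcal O_{\mathfrak m}=\bigoplus_{\alpha,\alpha'}\operatorname{Hom}(W_\alpha,W_{\alpha'})\otimes\operatorname{Ext}^1\big(S(s_\alpha,r_\alpha],S(s_{\alpha'},r_{\alpha'}]\big).$$
The Ext-group is nonzero exactly when the two segments are linked. It is then one-dimensional, and it is generated by the elementary cocycle on the arrow $c\to c+1$, for any $c$ with $s_{\alpha'}\le c\le r_\alpha$. This cocycle lies in $\mathfrak n$ exactly when $t_{\alpha'}(c+1)<t_\alpha(c)$.

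If the tokens meet at $c$, this inequality holds. Conversely, let $c$ be the largest index for which it holds. Then either $c=r_\alpha$, or $t_\alpha(c+1)<t_{\alpha'}(c+2)<t_{\alpha'}(c)$. In both cases the tokens meet at $c$.

Lemma 4.1(3) now shows that, as a subbundle of the trivial bundle with fibre $\operatorname{Ext}^1(M,M)$,
$$\mathcal N=\bigoplus_{b\to a\text{ in }\Gamma'}\mathcal{H}om(V_a/U_a,U_b).$$
Thus $e(\mathcal N)=\pm e_{\Gamma'}$. By (2.b) and Lemma 3.1, $[\nu:\mathfrak m]=\rho(\Gamma')=\rho(\Gamma)$. ∎

## 5. Squares of linear forms

In this section $\mathbb F$ has odd characteristic $p$, and we show that $\rho$ is PSPACE-hard. Put
$$A_n=\mathbb F_p[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2).$$

We start from the following problem, which is PSPACE-complete by [GKMP].

**CONN.** Given a 3-CNF formula $\phi$ and two satisfying assignments $\sigma_0,\sigma_1$, decide whether $\sigma_0$ can be changed into $\sigma_1$ one variable at a time, keeping $\phi$ satisfied.

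**Proposition 5.1.** *Given an instance of CONN and an odd prime $p$, one can construct in polynomial time four ideals of $A_n$, generated by linear forms, whose dimensions determine the answer. The number $n$ is independent of $p$ and polynomial in the size of the instance.*

*Proof.* Let $b_1,\dots,b_N$ be the variables. We may assume that $\phi$ has at least one clause, and that no clause contains a variable together with its negation.

We first build a multigraph of *states*, with edges labelled by literals. It consists of $N+2$ paths that share only their initial state $o$.

- For each $i$, there is a path to a state $f_i$, with one step for each clause. This step consists of parallel edges, labelled by the literals of the clause that do not involve $b_i$. There may be no such edges.
- For $\epsilon=0,1$, there is a path of $N$ edges to a state $g_\epsilon$, labelled by the $N$ literals true in $\sigma_\epsilon$.

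Let $P_0$ be the $\mathbb F_p$-space with the states as basis. For $i\ge1$, let $P_i$ have basis $b_i,\bar b_i$. In $P=\bigoplus P_i$, list the following vectors $\lambda_1,\dots,\lambda_n$:

- all basis vectors, and all sums of two basis vectors from the same $P_i$;
- $f-f'+\xi$, for each edge $\{f,f'\}$ with label $\xi$;
- $f_i+b_i-\bar b_i$, for each $i$.

Since $p$ is odd, the algebra $C=\operatorname{Sym}(P)/(\lambda_1^2,\dots,\lambda_n^2)$ is defined by the relations
$$P_i^2=0,\qquad f\xi=f'\xi,\qquad f_ib_i=f_i\bar b_i.$$

A *configuration* is a monomial containing at most one basis vector from each $P_i$. The last two relations define moves between configurations. The state may cross an edge whose label is present, and the literal of $b_i$ may be flipped when the state is $f_i$. The connected components of the resulting graph of configurations give a basis of $C$. Factoring out $g_\epsilon$ removes the components in which that state occurs. Hence
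$$\dim C-\dim C/(g_0)-\dim C/(g_1)+\dim C/(g_0,g_1)\tag{5.1}$$
counts the components in which both $g_0$ and $g_1$ occur.

Consider a sequence of moves from state $g_0$ to state $g_1$. No literal changes before the first visit to $o$, and every edge between $g_0$ and $o$ is crossed. So the literals then form the full assignment $\sigma_0$. Similarly, they form $\sigma_1$ at the last visit to $o$. Between consecutive visits to $o$, at most one variable $b_i$ changes. It can change only if $f_i$ is reachable, that is, if $\phi$ holds for both values of $b_i$. Thus the instance is positive. Conversely, a positive instance gives such a sequence of moves. So (5.1) is nonzero exactly for positive instances.

Finally, $x_i\mapsto\lambda_i$ presents each algebra in (5.1) as a quotient of $A_n$ by linear forms. These are found by Gaussian elimination. ∎

The next construction uses the Frobenius map in an essential way.

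**Proposition 5.2.** *Let $I\ne0$ be an ideal of $A_n$ generated by linear forms. In time polynomial in $n$ and $p$, one can construct a datum $\Gamma$ with $O(n)$ vertices such that $\rho(\Gamma)=2\dim I$. Its dimensions and its numbers of parallel arrows are polynomial in $n$ and $p$.*

*Proof.* Choose $\theta,\eta\in\mathbb F_p$ with $1+\theta^2+\eta^2=0$. Start from at most $n$ linear generators of $I$, and replace each generator $\ell$ by $\pm\ell,\pm\theta\ell,\pm\eta\ell$. We obtain generators $\ell_1,\dots,\ell_r$, with $6\le r\le6n$, such that
$$\sum_j\ell_j=0,\qquad\sum_{j<j'}\ell_j\ell_{j'}=0.\tag{5.2}$$
Write $\ell_j=\sum_im_{ij}x_i$ with integers $0\le m_{ij}<p$. Choose $1\le a_j\le p$ so that $p$ divides $a_j+\sum_im_{ij}$. Put $S=\sum a_j+\sum m_{ij}$, and let $q$ be the least power of $p$ with $q\ge S$.

Let $\mathcal T$ be the polynomial ring over $\mathbb F_p$ in $x_1,\dots,x_n,z_1,\dots,z_r,h,h',w$, modulo the $q$-th powers of the variables. Consider the product $e=e_1e_2e_3$, where
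$$\begin{aligned}
e_1&=(h'-h)^{q-1}(h'-w)^{q-3}\prod_j(z_j-h)^{q-2}\prod_ix_i^{q-2},\\
e_2&=\prod_j(z_j-w),\\
e_3&=h^{q+1-S}\prod_jz_j^{a_j}\prod_{i,j}(z_j-x_i)^{m_{ij}}.
\end{aligned}$$

We first check that the rank of $e$ on $\mathcal T$ is of the form $\rho(\Gamma)$. A factor $X^a$, with $X$ a variable, can be dropped if the relation $X^q=0$ is replaced by $X^{q-a}=0$. All resulting exponents are at least $2$. Every remaining factor is a difference $X_a-X_b$, with $X_a\in\{h',z_j\}$ and $X_b\in\{h,w,x_i\}$.

Take one vertex for each variable, with $d_a$ equal to its exponent of nilpotency. Put $u_a=1$ for variables in the first set and $u_b=d_b-1$ for those in the second. Add an arrow $a\to b$ for each factor $X_a-X_b$. With $X_a=-c_1(U_a)$ and $X_b=-c_1(V_b/U_b)$, the product of these factors is $e_\Gamma$, as required.

It remains to compute the rank. We do so by passing successively to quotients by annihilators.

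As $q$ is a power of $p$, the ideal defining $\mathcal T$ is invariant under linear changes of variables. Use $h'-h$, $u=w-h'$ and $y_j=z_j-h$ in place of $h'$, $w$ and $z_j$. Then
$$\mathcal T/\operatorname{Ann}(e_1)=A_n\otimes\mathbb F_p[u,y_1,\dots,y_r]/(u^3,y_j^2)\otimes\mathbb F_p[h]/(h^q).$$
In this ring $h'=h$ and $e_2=\prod_j(y_j-u)$.

Let $B$ be the quotient of the middle factor by the annihilator of $e_2$. It is a graded Frobenius algebra $B_0\oplus B_1\oplus B_2$. Taking the coefficient of $u^2y_1\cdots y_r$ after multiplying by $e_2$ gives its trace:
$$\int u^2=1,\qquad\int uy_j=-1,\qquad\int y_jy_{j'}=1\ \ (j\ne j'),\qquad\int y_j^2=0.$$
The elements $u,u+y_1,\dots,u+y_r$ are orthogonal, with squares $1,-1,\dots,-1$. In particular, the $y_j$ are linearly independent in $B_1$.

Since $x_i^2=y_j^2=0$, in $(A_n\otimes B)[h^{\pm1}]$ we have
$$z_j-x_i=h\,(1+y_j/h)(1-x_i/h)(1+x_iy_j/h^2).$$
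In $e_3$, the total exponent of each $1+y_j/h$ is divisible by $p$, by the choice of $a_j$. The same holds for each $1-x_i/h$, by (5.2). These factors therefore contribute $1$.

Put $Q=\sum_j\ell_jy_j$. We have $B_3=0$, and all products $y_jy_{j'}$ with $j\ne j'$ are equal. So (5.2) gives
$$e_3=h^{q+1}\prod_j(1+\ell_jy_j/h^2)=h^{q+1}+h^{q-1}Q.$$
Modulo $h^q$ this is $h^{q-1}Q$. Hence the rank of $e$ equals the rank of $Q$ on $A_n\otimes B$.

On $A_n\otimes B_0$, the kernel of $Q$ is $\operatorname{Ann}I$. As $A_n$ is Frobenius, this part has rank $\dim I$. On $A_n\otimes B_1$, the image of $Q$ is $I\otimes B_2$, because the pairing on $B_1$ is nondegenerate and the $y_j$ are independent. The total rank is $2\dim I$. ∎

Combining Proposition 5.2, Corollary 3.2 and Theorem 4.2 gives the following.

**Corollary 5.3.** *Given $I$ as above, one can construct in time polynomial in $n$ and $p$ a multisegment $\mathfrak m$ and a word $\nu$ such that $[\nu:\mathfrak m]=2\dim I$. They are supported on $\{1,\dots,K\}$, where $K=O(n^2\log(np))$.*

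The logarithmic dependence of $K$ on $p$ is what allows us to reach symmetric groups.

## 6. Simple modules of symmetric groups

In this section we transfer Corollary 5.3 to the basic representation and prove the main theorem.

Let $H_n$ be either $\mathbb F_p\mathfrak S_n$, with $e=p$, or the Hecke algebra of $\mathfrak S_n$ over $\overline{\mathbb F}_p$ at a primitive $e$-th root of unity. Assume $e\ge3$. By [BK], $H_n$ is the level one cyclotomic quiver Hecke algebra of the cyclic quiver $\Delta_e$. Under this isomorphism, the $e(\mathbf i)$ are the projections onto the Jucys–Murphy weight spaces.

The modular branching rules [Kl, Br] state that $\tilde f_cD^\lambda=D^{\tilde f_c\lambda}$ whenever the crystal operator $\tilde f_c$ is defined on the $e$-regular partition $\lambda$. The partition $\tilde f_c\lambda$ is computed in polynomial time by the signature rule. For $K<e$, we regard the linear quiver on $J=\{1,\dots,K\}$ as a full subquiver of $\Delta_e$.

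**Lemma 6.1.** *Let $\mathfrak m$ be supported on $J$, with dimension vector $\beta$ of total size $n_0$. In time polynomial in $n_0$ and $e$, one can find $e$-regular partitions $\kappa,\mu$ and a weight $\mathbf j$ of $D^\kappa$ such that, for every sequence $\mathbf i$ of content $\beta$,*
$$\dim e(\mathbf j\mathbf i)D^\mu=\dim e(\mathbf j)D^\kappa\cdot\dim e(\mathbf i)L(\mathfrak m).$$

*Proof.* Let $\kappa$ be the $e$-core whose abacus has $2n_0e(e-1-c)$ beads on runner $c$, for $0\le c<e$. For each $c\in J$, it has no removable $c$-node and $2n_0e$ addable $c$-nodes. Since $D^\kappa=S^\kappa$, no weight of $D^\kappa$ ends in a letter of $J$. Take for $\mathbf j$ the residue sequence of any standard $\kappa$-tableau.

Let $N$ be a quiver Hecke module of a fixed content supported on $J$, with simple head. The weights of $D^\kappa\circ N$ are shuffles of weights of the two factors. Therefore its restriction to the parabolic subalgebra from which it was induced is exactly $D^\kappa\boxtimes N$. This restriction generates the induced module. So every proper submodule restricts into $D^\kappa\boxtimes\operatorname{rad}N$, and $D^\kappa\circ N$ has a simple head $\Phi(N)$. If $N$ is simple, the restriction of $\Phi(N)$ is $D^\kappa\boxtimes N$.

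For $L$ simple and $c\in J$, both $\tilde f_c\Phi(L)$ and $\Phi(\tilde f_cL)$ are simple quotients of $D^\kappa\circ(L\circ L(c))$. They are therefore isomorphic. By Lemma 2.2,
$$\Phi(L(\mathfrak m))=\tilde f_{c_1}^{\,a_1}\cdots\tilde f_{c_T}^{\,a_T}D^\kappa.$$

Each crystal operator lowers the pairing of the weight with a simple coroot by at most $2$. The pairings indexed by $J$ therefore remain positive during these $n_0$ steps. So $\mu=\tilde f_{c_1}^{\,a_1}\cdots\tilde f_{c_T}^{\,a_T}\kappa$ is defined, and $\Phi(L(\mathfrak m))=D^\mu$. ∎

**Theorem 6.2.**

1. *For symmetric groups, the function $(p,\mu,\mathbf i)\mapsto\dim e(\mathbf i)D^\mu$ is computable in polynomial space and is PSPACE-hard.*
2. *Fix an odd prime $p$. For Hecke algebras over $\overline{\mathbb F}_p$, the function $(e,\mu,\mathbf i)\mapsto\dim e(\mathbf i)D^\mu$ is PSPACE-hard. So is the function $(\nu,\mathfrak m)\mapsto[\nu:\mathfrak m]$.*

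*Proof.* Take an instance of CONN, and let $n$ be as in Proposition 5.1. We must find the dimensions of four ideals. By Corollary 5.3, each is determined by a number $[\nu:\mathfrak m]$ with $K=O(n^2\log(np))$. This proves the last assertion.

For (1), use Bertrand's postulate to choose an odd prime $p=O(n^3)$ exceeding this bound on $K$, and put $e=p$. For (2), choose $e>K$ prime to $p$ and of polynomial size. In either case, (2.a) and Lemma 6.1 give
$$[\nu:\mathfrak m]=\frac{\dim e(\mathbf j\,\mathbf i(\nu))D^\mu}{\nu!\,\dim e(\mathbf j)D^\kappa}.$$
Thus eight weight multiplicities decide the instance.

It remains to prove the upper bound in (1). Now let $n=|\mu|$. Let $\mathsf r$ and $\mathsf c$ be the row sum and the signed column sum of a $\mu$-tableau. Then $S^\mu=\mathbb F_p\mathfrak S_n\mathsf{cr}$. The kernel of right multiplication by $\mathsf c$ on $S^\mu$ is the radical of its standard bilinear form. Hence $D^\mu\cong\mathbb F_p\mathfrak S_n\mathsf{crc}$ by [Ja].

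If $L_1,\dots,L_n$ are the Jucys–Murphy elements and $p^t\ge n!$, then
$$e(\mathbf i)=\prod_k\big(1-(L_k-i_k)^{p-1}\big)^{p^t}.$$
So $\dim e(\mathbf i)D^\mu$ is the rank of the operator $a\mapsto e(\mathbf i)\,a\,\mathsf{crc}$ on $\mathbb F_p\mathfrak S_n$.

By repeated squaring, its matrix is obtained from explicit $n!\times n!$ matrices by polynomially many sums and products. Its entries can therefore be computed in polynomial space. Matrix rank over a field lies in $\mathrm{NC}^2$ [Mu], so it requires space only polylogarithmic in the size of the matrix [Bo]. This is polynomial in the size of the input. ∎

## 7. Decomposition numbers

In this section we draw the consequence for the numbers $d_{\lambda\mu}=[S^\lambda:D^\mu]$.

Recall that GapP is the class of differences of two $\#\mathrm P$ functions. It formalizes a signed count of objects of polynomial size that can be recognized in polynomial time. It is closed under exponentially long sums and polynomially long products [FFK]. The counting hierarchy $\mathrm{CH}\subseteq\mathrm{PSPACE}$ is the union of $\mathrm{PP},\mathrm{PP}^{\mathrm{PP}},\dots$.

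**Theorem 7.1.** *Let $d$ be the function $(p,\lambda,\mu)\mapsto d_{\lambda\mu}$ for symmetric groups. Then $\mathrm{PSPACE}\subseteq\mathrm P^{\#\mathrm P^{d}}$. Moreover:*

1. *if $d\in\mathrm{GapP}$, then $\mathrm{PSPACE}=\mathrm P^{\#\mathrm P}$;*
2. *if $d$ is computable in polynomial time with an oracle in $\mathrm{CH}$, then $\mathrm{CH}=\mathrm{PSPACE}$ and the counting hierarchy collapses.*

*The same holds for Hecke algebras over $\overline{\mathbb F}_p$, for each fixed odd prime $p$.*

*Proof.* The part of the decomposition matrix indexed by $e$-regular partitions is unitriangular for the dominance order. Inverting it gives
$$\dim e(\mathbf i)D^\mu=\sum_{\mu=\mu_0\lhd\dots\lhd\mu_t}(-1)^t\,d_{\mu_0\mu_1}\cdots d_{\mu_{t-1}\mu_t}\,\dim e(\mathbf i)S^{\mu_t},$$
where the sum is over chains of $e$-regular partitions of $n$. The sum of the squares of the parts increases strictly along a chain, so $t\le n^2$. The last factor counts standard tableaux with residue sequence $\mathbf i$.

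Thus the left-hand side lies in GapP relative to the oracle $d$, and it lies in GapP itself if $d$ does. Theorem 6.2 now gives the inclusion and (1). In case (2), the inclusion places PSPACE in a fixed level of CH. ∎

**Remark 7.2.** In characteristic zero the decomposition numbers of Hecke algebras do lie in GapP. We sketch this standard fact for comparison only. A bar-invariant monomial of [DX, §8] acts on the vacuum vector by a signed sum over chains of partitions. Inverting the resulting unitriangular matrix, and then solving the recursion for the canonical basis, introduces only further sums over chains of polynomial length. Theorem 7.1 shows that no formula of this kind exists in characteristic $p$ unless $\mathrm{PSPACE}=\mathrm P^{\#\mathrm P}$.

**Remark 7.3.** Our argument leaves three questions open. For symmetric groups the prime is part of the input, and we do not treat a fixed prime. For Hecke algebras we do not treat characteristic $2$. Finally, we prove that the decomposition numbers are PSPACE-hard only under the counting reductions of Theorem 7.1, whereas the formal characters are hard under polynomial-time reductions.
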